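# Soliton resolution and asymptotic stability of lumps for the KP-I equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution for the KP-I equation on the plane. For an open dense set of data in a weighted energy space, with no restriction on size, the solution converges in the energy norm to a finite sum of lumps plus a free wave. The lumps have the same parameters as $t\to+\infty$ and as $t\to-\infty$. We also prove that the lump, and every multi-lump with distinct velocities, is asymptotically stable.

## 1. Introduction

The KP-I equation
$$u_t+u_{xxx}+6uu_x=3\partial_x^{-1}u_{yy},\qquad (x,y)\in\mathbb R^2, \tag{1.1}$$
conserves
$$\mathcal M(u)=\int u^2,\qquad \mathcal E(u)=\|u\|_{\dot E}^2-2\int u^3,\qquad\text{where }\ \|u\|_{\dot E}^2=\int u_x^2+3(\partial_x^{-1}u_y)^2 .$$
The energy space $E$ consists of the real functions with $\|u\|_E^2=\mathcal M(u)+\|u\|^2_{\dot E}<\infty$. It embeds in $L^p$ for $2\le p\le6$. Ionescu, Kenig and Tataru [10] proved that each $u_0\in E$ gives a global solution, bounded and continuous in $E$, which conserves $\mathcal M$ and $\mathcal E$. It is unique in this class [7]. We write $W(t)$ for the linear group, with multiplier $e^{it(\xi^3+3\eta^2/\xi)}$.

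For $\kappa=a+ib$ with $b>0$, and $\gamma\in\mathbb C$, the *lump*
$$Q_{\kappa,\gamma}=2\partial_x^2\log\Big(|x-2\kappa y+12\kappa^2t+\gamma|^2+\frac1{4b^2}\Big)$$
is a travelling wave. Its velocity $12(|\kappa|^2,a)$ determines $\kappa$.

More generally, take distinct $\kappa_j=a_j+ib_j\in\mathbb C_+$ and any $\gamma_j\in\mathbb C$, for $1\le j\le N$. Put $\mathcal K=\{\kappa_j,\bar\kappa_j\}_j$, $\gamma_{\kappa_j}=\gamma_j$ and $\gamma_{\bar\kappa_j}=\bar\gamma_j$. Define a matrix $\mathsf M$ indexed by $\mathcal K$:
$$\zeta_\kappa=x-2\kappa y+12\kappa^2t+\gamma_\kappa,\qquad \mathsf M_{\kappa\kappa}=i\zeta_\kappa,\qquad \mathsf M_{\kappa\kappa'}=\frac1{\kappa-\kappa'}\quad(\kappa\ne\kappa').$$
Then $R=2\partial_x^2\log|\det\mathsf M|$ is the *$N$-lump solution* of [16].

### Previous results

The known nonlinear stability theorems for KP-I solitons are orbital. On the cylinder, Rousset and Tzvetkov [19] found the critical speed for stability of the line soliton. Yamazaki [21] proved stability at that speed, and for the nearby Zaitsev solitons, which are periodic chains of lumps. On the plane, line solitons are unstable. Liu and Wei [12] proved that the lump is orbitally stable, and Liu, Wei and Yang [13] proved that it is the unique ground state.

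These results do not say what a solution converges to. Inverse scattering heuristics [5] and numerics [11] predict a decomposition into lumps and radiation. The rigorous results are as follows.

- For small data, where there are no lumps, asymptotics were proved by Hayashi and Naumkin [9], by Harrop-Griffiths, Ifrim and Tataru [8] (including $L^2$ scattering), and by Donmazov, Liu and Perry [4]. Formal asymptotics go back to [15].
- For large data, Mendez, Muñoz, Poblete and Pozo [17] proved local decay in certain regions of the plane.
- For KP-II, which has no lumps, Chen [3] recently proved scattering for large localized data.

To my knowledge, neither soliton resolution for KP-I nor asymptotic stability of a single lump was known.

### Results

Let $D=-i\partial_x$. Fix $\nu\in(\frac12,1)$, and let $X\subset E$ be the space with norm
$$\|u\|_X=\|u\|_E+\|\langle y\rangle^\nu u\|_{L^2}+\||D|^{-1/2}u\|_{L^2}.$$
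It contains all $N$-lumps and all Schwartz functions of finite energy.

**Theorem 1 (soliton resolution).** *There is an open dense set $\mathcal O\subset X$, containing $0$ and all $N$-lumps, with the following property. For each $u_0\in\mathcal O$ there are $N\ge0$, distinct $\kappa_1,\dots,\kappa_N\in\mathbb C_+$, numbers $\gamma_j\in\mathbb C$ and $u_\pm\in E$ such that the solution of (1.1) satisfies*
$$\lim_{t\to\pm\infty}\Big\|u(t)-\sum_{j=1}^NQ_{\kappa_j,\gamma_j}(t)-W(t)u_\pm\Big\|_E=0 .$$
*Moreover,*
$$\mathcal M(u_0)=16\pi\sum_jb_j+\|u_\pm\|_{L^2}^2,\qquad \mathcal E(u_0)=64\pi\sum_jb_j(3a_j^2-b_j^2)+\|u_\pm\|^2_{\dot E}. \tag{1.2}$$

**Theorem 2 (asymptotic stability).** *Let $R_0$ be an $N$-lump and let $\varepsilon>0$. If $\|u_0-R_0(0)\|_X$ is small enough, there are an $N$-lump $R$, with parameters within $\varepsilon$ of those of $R_0$, and $u_\pm\in E$ such that*
$$\sup_{t\in\mathbb R}\|u(t)-R(t)\|_E<\varepsilon,\qquad \lim_{t\to\pm\infty}\|u(t)-R(t)-W(t)u_\pm\|_E=0 .$$

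The set $\mathcal O$ is defined by a spectral condition in Section 3, and $u_\pm$ is given explicitly by (7.4). Since the $\gamma_j$ are the same at both ends of time, even large radiation causes no shift of the lumps. By (1.2), every datum in $\mathcal O$ with negative energy produces at least one lump.

Theorem 1 cannot hold on all of $X$, because the higher rational travelling waves of [18] lie in $X$ and are not lumps. We do not treat data outside $\mathcal O$, or the cylinder.

### Method

We use the nonlocal Riemann–Hilbert problem of Manakov [14] and Fokas–Ablowitz [5], where the pole condition (3.1) appears. Its triangular factorization and positivity come from Zhou [22]. Identities like (2.5) belong to the resolvent approach of [1]. We prove what we need from this theory for large data in $X$.

We then compute the weak limits of the solution in moving frames and against free waves. Finally, a determinant identity and a Miura substitution show that these limits carry all the mass and energy. Upgrading a weak limit by a norm identity is also the strategy of [3].

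**Notation.** We write $L^pL^q=L^p_yL^q_x$ and $(f\otimes g)h=f\int gh$. Fourier transforms are unitary, and inner products are linear in the first entry. Hilbert–Schmidt operators are identified with their kernels, with norm $\|\cdot\|_2$. We use the one-dimensional Schrödinger Strichartz estimates [2] and standard properties of regularized determinants [20].

## 2. The resolvent

In Sections 2–4, $t$ is a fixed parameter. Put
$$\theta(k)=kx-k^2y+4k^3t .$$
Substituting $\psi=e^{i\theta(k)}m$ in
$$i\psi_y+\psi_{xx}+u\psi=0 \tag{2.1}$$
gives $(P_k+u)m=0$, where $P_k=i\partial_y-D^2-2kD$. For $\operatorname{Im}k\ge0$ define
$$G_kf(y)=i\int_{-\infty}^ye^{-i(y-y')(D^2+2kD)}1_{D<0}f(y')\,dy'-i\int_y^\infty e^{-i(y-y')(D^2+2kD)}1_{D>0}f(y')\,dy', \tag{2.2}$$
and set $G_{\bar k}=G_k^*$. Thus the two frequency projections are interchanged in the lower half-plane. For real $s$ we distinguish $s+i0$ from $s-i0$.

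We have $P_kG_k=-1$. A Fourier transform in $x$ gives the *Liouville property*: for nonreal $k$, the only solution of $P_kf=0$ in $L^\infty L^2$ is zero.

For $\operatorname{Im}k\ge0$, the convolution kernel of $G_k$ satisfies
$$e^{i(kx-k^2y)}G_k(x,y)=G_{0+i0}(x,y)+\frac i{2\pi}\int_0^ke^{i(lx-l^2y)}\,dl. \tag{2.3}$$
This follows by substituting $l=k+\xi$ in (2.2).

We use the spaces
$$\mathsf S=C_b(\mathbb R_y;L^2_x)\cap L^4L^\infty\subset L^8L^4,\qquad \mathsf N=L^1L^2+L^{8/7}L^{4/3},\qquad Y=L^1L^2\cap L^{4/3}L^2\supset X .$$
Multiplication by a real $u\in Y$ maps $\mathsf S$ to $L^1L^2$. Write $u=u_1u_2$ with $u_2=|u|^{1/2}$ and $u_1=u_2\operatorname{sgn}u$. Then $u_1:L^2\to\mathsf N$ and $u_2:\mathsf S\to L^2$ are bounded and depend continuously on $u$. Set $B_k=u_2G_ku_1$.

**Lemma 2.1.** *The operators $G_k:\mathsf N\to\mathsf S$ are uniformly bounded. On $L^2(\mathbb R^2)$, $B_k$ is compact, holomorphic in each open half-plane, and norm continuous up to the boundary. For large $|k|$, the inverse $(1-B_k)^{-1}$ exists and is uniformly bounded, locally uniformly in $u\in Y$.*

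*Proof.* It suffices to treat $\operatorname{Im}k\ge0$. For real $k$, a Galilean transformation and the Strichartz estimates bound each term of (2.2). The kernels are Fresnel integrals, so $|G_k(x,y)|\le C|y|^{-1/2}$. For nonreal $k$, each term is the Poisson integral of its boundary values and obeys the same bounds.

By these bounds we may approximate $u$ by a bounded, compactly supported function. Compactness, continuity and holomorphy then follow from the kernel bound and (2.3).

Let $|k|\to\infty$ with $\operatorname{Re}k\ge0$. For $y<0$, rotating the $\xi$ contour by $\pi/4$ gives
$$|G_k(x,y)|\le\int_0^\infty e^{r|x|-r^2|y|-r|k||y|}\,dr\to0 .$$
By dominated convergence and Young's inequality, the advanced part of $B_k$ tends to zero in norm.

Cut the $y$-axis into finitely many intervals on which $\|u\|_{L^{4/3}L^2}$ is small. The retarded part is then block triangular, with diagonal blocks of norm at most $1/2$. Hence one minus the retarded part has a uniformly bounded inverse. For $\operatorname{Re}k\le0$, interchange the two parts. Local uniformity holds because $B_k$ is continuous in $u$, uniformly in $k$. ∎

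Call $k$ *exceptional* if $1-B_k$ is not invertible. Equivalently, $\phi=G_k(u\phi)$ for some nonzero $\phi\in\mathsf S$. At all other points define
$$H_k=(1-G_ku)^{-1}G_k=G_k+G_ku_1(1-B_k)^{-1}u_2G_k:\mathsf N\to\mathsf S,$$
$$\mu(k)=H_ku,\qquad m=1+\mu,\qquad \psi=e^{i\theta}m,\qquad d(k)=\int u\,\mu(k)\,dx\,dy. \tag{2.4}$$
Then $\mu=G_k(um)$, $H_{\bar k}=H_k^*$ and $d(\bar k)=\overline{d(k)}$. Also $(1-B_k)^{-1}=1+u_2H_ku_1$. By the analytic Fredholm theorem, $H_k$ is meromorphic off $\mathbb R$, with poles exactly at the exceptional points.

For $f\in\mathsf N$, both $G_kf(y)\in L^2_x$ and $u_2G_kf\in L^2$ are continuous in $k$ up to $\mathbb R$, by dominated convergence and density. So $H_kf(y)$ and $d(k)$ are continuous at nonexceptional real points.

**Lemma 2.2.** *Let $\mathcal H_k=e^{i\theta(k)}H_ke^{-i\theta(k)}$, acting on test functions, and let $\psi^*(k)=\overline{\psi(\bar k)}$. At nonexceptional $k\in\mathbb C_+$,*
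$$\partial_k\mathcal H_k=\frac i{2\pi}\,\psi(k)\otimes\psi^*(k). \tag{2.5}$$
*In particular, the leading Laurent coefficient at any pole has rank one.*

*Proof.* Put $\mathcal G_k=e^{i\theta}G_ke^{-i\theta}$. By (2.3), $\partial_k\mathcal G_k=\frac i{2\pi}e^{i\theta}\otimes e^{-i\theta}$. For compactly supported $u$,
$$\partial_k\mathcal H_k=(1+\mathcal H_ku)(\partial_k\mathcal G_k)(1+u\mathcal H_k),$$
which is (2.5). The general case follows by approximation in $Y$. ∎

We also use the Gohberg–Sigal theorem [6]. Let $T(k)$ be a holomorphic family of the form identity plus compact, invertible in a punctured neighbourhood of $\kappa$.

- The *multiplicity* $n=\frac1{2\pi i}\operatorname{tr}\oint T^{-1}T'\,dk$ is an integer, at least the order of the pole of $T^{-1}$.
- One has $n=1$ exactly when the pole is simple with residue of rank one.
- Small holomorphic perturbations preserve the total multiplicity inside the contour.
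- Inserting a factor $k$ in the integral gives the sum of the enclosed poles, counted with multiplicity.

## 3. Scattering data

Call a real $u\in Y$ *generic* if it has no real exceptional point and all poles of $H_k$ are simple. **Let $\mathcal O$ be the set of generic elements of $X$.**

By Lemma 2.1, a generic $u$ has a finite set of poles $\mathcal K=\{\kappa_j,\bar\kappa_j\}$. By Lemma 2.2, each has multiplicity one. The Gohberg–Sigal theorem and Lemma 2.1 therefore show that genericity is an open condition in $Y$, and that the poles move continuously. In particular, $\mathcal O$ is open.

### The poles

Let $\phi_\kappa=\operatorname{Res}_\kappa\mu$. Near $\kappa$, write $\psi=\psi_{-1}(k-\kappa)^{-1}+\psi_0+\cdots$.

**Lemma 3.1.** *For generic $u$, each $\phi_\kappa$ is nonzero. There are constants $\gamma_\kappa$, continuous in $u$ and satisfying $\gamma_{\bar\kappa}=\bar\gamma_\kappa$, such that*
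$$\psi_0=-i\gamma_\kappa\psi_{-1}. \tag{3.1}$$
*Moreover, $\operatorname{Res}_{\kappa_j}d=2\pi i$.*

*Proof.* Let $\kappa=\kappa_j$. The double pole in (2.5) gives
$$0\ne\operatorname{Res}_\kappa H=-\frac i{2\pi}\phi_\kappa\otimes\overline{\phi_{\bar\kappa}}.$$
Applying this operator to $u$ gives $\int u\overline{\phi_{\bar\kappa}}=2\pi i$. This integral equals $\operatorname{Res}_\kappa d$, since $d(\bar k)=\overline{d(k)}$.

A derivative has no residue, so (2.5) also gives
$$\psi_0\otimes\psi^*_{-1}+\psi_{-1}\otimes\psi_0^*=0 .$$
Hence $\psi_0=-i\gamma\psi_{-1}$ and $\psi_0^*=i\gamma\psi^*_{-1}$ for some constant $\gamma$. These are (3.1) at $\kappa$ and at $\bar\kappa$. Continuity follows by writing the Laurent coefficients as contour integrals. ∎

### The real axis

Let $\Psi_0(y)g=(2\pi)^{-1/2}\int e^{i\theta(k)}g(k)\,dk$. This is unitary from $L^2_k$ to $L^2_x$.

For real $u\in Y$, solutions $\chi\in\mathsf S$ of (2.1) have $y$-independent inner products. By the Strichartz estimates, they have limits
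$$\chi^{\rm in}=\lim_{y\to-\infty}\Psi_0^*\chi,\qquad \chi^{\rm out}=\lim_{y\to+\infty}\Psi_0^*\chi,$$
and either limit can be prescribed. The unitary operator $\Sigma:\chi^{\rm in}\mapsto\chi^{\rm out}$ is strongly continuous in $(u,t)$.

Call an invertible operator $1+K$ *upper* if $K$ is Hilbert–Schmidt and $K(l,s)$ is supported in $l<s$. Define *lower* in the same way with $l>s$. Upper operators map each $L^2(-\infty,s)$ onto itself, and lower operators do the same for $L^2(s,\infty)$. Each class is a group, and only the identity belongs to both.

**Lemma 3.2.** *If $\Sigma=UL^{-1}$ with $U$ upper and $L$ lower, then $u$ has no real exceptional point.*

*Proof.* Suppose $\phi=G_{s+i0}(u\phi)$, and let $\chi=e^{i\theta(s)}\phi$. By (2.2), $\chi^{\rm in}$ is supported in $(s,\infty)$ and $\chi^{\rm out}$ in $(-\infty,s)$. Thus $L^{-1}\chi^{\rm in}=U^{-1}\chi^{\rm out}$ is supported in both sets, and $\phi=0$. The case $s-i0$ follows by taking adjoints. ∎

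For real $s$ write $\mu_\pm(s)=\mu(s\pm i0)$, and similarly $\psi_\pm$. Define $\Psi_\pm(y)$ like $\Psi_0(y)$, with $\psi_\pm$ in place of $e^{i\theta}$.

**Lemma 3.3.** *Let $u\in\mathcal O$. Then $\sup_y\|\mu_\pm\|_{L^2_{s,x}}<\infty$. There is a positive invertible operator $A=1+F$, independent of $y$, with $F$ Hilbert–Schmidt and continuous in $u\in\mathcal O$, such that*
$$\psi_+(k)-\psi_-(k)=\int F(k,l)\psi_-(l)\,dl,\qquad \|\Psi_-(y)\|^2=\|A^{-1}\|. \tag{3.2}$$
*There are an upper operator $U$ and a lower operator $L$ with*
$$A^{\mathsf T}=U^*U=L^*L,\qquad \Sigma=UL^{-1}, \tag{3.3}$$
$$\|(U-1)(\cdot,s)\|_{L^2}^2-\|(L-1)(\cdot,s)\|_{L^2}^2=\frac1\pi\operatorname{Im}d(s+i0). \tag{3.4}$$
*Finally, with $J=\mu_+-\mu_-$,*
$$\mu(k)=p(k)+\frac1{2\pi i}\int\frac{J(l)}{l-k}\,dl,\qquad p(k)=\sum_{\kappa\in\mathcal K}\frac{\phi_\kappa}{k-\kappa}. \tag{3.5}$$

*Proof.* Plancherel's theorem in $s$, applied to (2.2), gives
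$$\sup_y\|G_sf(y)\|_{L^2_{s,x}}^2\le\pi\||D|^{-1/2}f\|_{L^2}^2 .$$
Hence $\sup_y\|G_su(y)\|_{L^2_sH^1_x}\lesssim\|u\|_X$, and so $\|uG_su\|_{L^2_sL^1_yL^2_x}\lesssim\|u\|_X^2$. Now $\mu=G_su+H_s(uG_su)$, and $H_s$ is uniformly bounded. This proves the first claim, together with continuity in $u$.

Put $V_\pm(y)=\Psi_0^*\Psi_\pm$. Then $V_\pm-1$ is bounded in Hilbert–Schmidt norm, and its column at $s$ is $(2\pi)^{-1/2}\Psi_0^*(e^{i\theta(s)}\mu_\pm(s))$. By (2.2), each column converges in $L^2$ as $y\to\pm\infty$. Thus $V_\pm$ has strong limits. The limiting kernel of $V_+-1$ is supported in $l<s$ at $+\infty$ and in $l>s$ at $-\infty$. For $V_--1$ the supports are reversed.

For $g\in C_c^\infty$, the functions $\Psi_\pm g$ are solutions of (2.1) in $\mathsf S$. So $V_-^*V_+$ and $V_+^*V_+$ are independent of $y$. Comparing supports at the two ends gives $V_-^*V_+=1$. Both $V_\pm$ are then invertible, by the Fredholm alternative.

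Define $A^{\mathsf T}=V_+^*V_+$, $U=V_+(+\infty)$ and $L=V_+(-\infty)$. Then $V_+=V_-A^{\mathsf T}$ and $V_-^*V_-=(A^{\mathsf T})^{-1}$. This proves (3.2) and (3.3). Integrating
$$\partial_y\|\mu_+(s)\|_{L^2_x}^2=2\operatorname{Im}\int u\mu_+(s)\,dx$$
over $y$ gives (3.4).

At fixed $y$, the function $\mu-p$ is bounded and holomorphic in each half-plane, with values in $L^2_x$ and square integrable boundary values. It therefore belongs to the Hardy space of each half-plane, which gives (3.5). ∎

We call $(\kappa_j,\gamma_j,F)$ the *scattering data* of $u$.

## 4. Generic data are dense

**Proposition 4.1.** *$\mathcal O$ is dense in $X$.*

*Proof.* The space $\mathcal D=\partial_xC_c^\infty(\mathbb R^2;\mathbb R)$ is dense in $X$. Indeed, first restrict the $x$-frequency to a compact subset of $\mathbb R\setminus\{0\}$, and then cut off and mollify the $x$-primitive.

Let $u\in\mathcal D$. By (2.3), $\mathcal G_k$ continues from $\mathbb C_+$ to an entire family, compact on $L^2$ of any disc. So $\mathcal H_k$ and (2.5) continue meromorphically to $\mathbb C$. The poles in $\overline{\mathbb C_+}$ are the exceptional points there, and they are finite in number.

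For such a pole $\kappa$, let $r$ be its order and $n\ge r$ its multiplicity for the family $1-\mathcal G_ku$. Define the nonnegative integer
$$\iota(u)=\sum_{\kappa\in\overline{\mathbb C_+}}\big(n^2-r+1_{\mathbb R}(\kappa)\big).$$
Given a nonempty open set $\mathcal U\subset X$, choose $u\in\mathcal U\cap\mathcal D$ minimizing $\iota$. We show that $u$ is generic.

*Step 1: consequences of minimality.* Consider $u+\lambda w$ with $w\in\mathcal D$ and $\lambda$ small and real. Its poles in $\overline{\mathbb C_+}$ lie near those of $u$.

If a pole splits into points of multiplicities $n_i$, then $\sum n_i^2\le(n-1)^2+1$, and its contribution to $\iota$ strictly decreases. If it does not split, its order cannot drop, because the Laurent coefficients are continuous. Its contribution then does not increase. It strictly decreases if the order rises, or if a real pole leaves $\mathbb R$.

By minimality, each pole $\kappa$ continues as a single pole $\kappa(\lambda)$ of the same order, and real poles stay real. By the Gohberg–Sigal formula, $\kappa(\lambda)$ is analytic in $\lambda$.

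*Step 2: transversality.* By Lemma 2.2, $\mathcal H_k=(k-\kappa)^{-r}\varphi\otimes\varphi^*+\cdots$ with $\varphi,\varphi^*\ne0$. The resolvent identities give $\varphi=\mathcal G_\kappa u\varphi$ and $\varphi^*=\mathcal G_\kappa^{\mathsf T}u\varphi^*$. We claim that
$$\int w\varphi\varphi^*\notin\mathbb R\quad\text{for some }w\in\mathcal D. \tag{4.1}$$

Take $y$ below the support of $u$. By (2.2), both $e^{-i\theta(\kappa)}\varphi$ and $e^{i\theta(\kappa)}\varphi^*$ lie in $L^2_x$ and have only positive frequencies. Up to a nonvanishing factor, the Fourier transform of the first at $\xi>0$ is $g(\kappa+\xi)$, where $g(l)=\int e^{-i\theta(l)}u\varphi$ is entire.

If $g\equiv0$, then (2.3) gives $\varphi=\mathcal G_ku\varphi$ for all $k$, contradicting Lemma 2.1. So the first function is nonzero, and the same argument applies to the second. Their product $\varphi\varphi^*$ is therefore a nonzero element of the Hardy space $H^1(\mathbb C_+)$.

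If (4.1) failed, $\operatorname{Im}(\varphi\varphi^*)$ would be independent of $x$, and hence zero. But a real function in this Hardy space vanishes. This proves (4.1).

*Step 3: conclusion.* Take $w$ as in (4.1). At $\lambda=0$ we have $\partial_\lambda\mathcal H_k=\mathcal H_kw\mathcal H_k$. By Step 1, the left side is
$$r\kappa'(0)(k-\kappa)^{-r-1}\varphi\otimes\varphi^*+O(|k-\kappa|^{-r}).$$
The right side has leading term $(k-\kappa)^{-2r}\big(\int w\varphi\varphi^*\big)\varphi\otimes\varphi^*$. Hence $r=1$ and $\kappa'(0)\notin\mathbb R$. Since real poles stay real, $\kappa$ is not real. ∎

## 5. The time evolution

**Proposition 5.1.** *If $u_0\in\mathcal O$, then $u(t)\in\mathcal O$ for all $t$. Its scattering data, defined with the phase $\theta$ at time $t$, are independent of $t$.*

*Proof.* *Step 1: the space $X$ is preserved.* Write $v=\partial_x^{-1}u_y$. Since $\partial_y\int u^2dx=-2\int u_xv\,dx$,
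$$E\subset L^\infty L^2\cap L^2H^1\subset L^2L^\infty\cap L^4L^\infty .$$
Thus $uu_x\in C(\mathbb R;Y)$.

Let $u^\epsilon$ be obtained from $u$ by the multiplier $\chi(\epsilon\xi)(1-\chi(\xi/\epsilon))\chi(\epsilon\eta)$, where $\chi$ is an even bump function equal to one near zero. Then $u^\epsilon$ solves (1.1) with the forcing term
$$f^\epsilon=6u^\epsilon u^\epsilon_x-6(uu_x)^\epsilon,$$
and $f^\epsilon\to0$ in $Y$, locally uniformly in $t$.

Take $\omega=\min(\langle y\rangle,n)^{2\nu}$. Computing with $u^\epsilon$ and passing to the limit gives $\frac d{dt}\int\omega u^2=-6\int\omega'uv$. Since $|\omega'|\le2\omega^{1/2}$, the norm $\|\langle y\rangle^\nu u(t)\|_{L^2}$ is locally bounded. Interpolation gives $u\in C(\mathbb R;Y)$. Duhamel's formula and $u\in L^\infty_tL^4_{x,y}$ bound the low frequencies of $|D|^{-1/2}u$. So $u(t)\in X$.

*Step 2: the Lax equation.* Work near a time at which $u$ is generic. The operator
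$$\mathcal B=-4\partial_x^3-6u\partial_x-3u_x+3iv$$
is formally skew-symmetric on $L^2_x$, and
$$[\partial_t-\mathcal B,\ i\partial_y+\partial_x^2+u]=u_t+u_{xxx}+6uu_x-3v_y .$$

At a nonexceptional $k$, the map $u\mapsto\mu(k)$ is analytic from $Y$ to $\mathsf S$ and commutes with translations. So the function $\mu^\epsilon$ associated with $u^\epsilon$, and all its spatial derivatives, are $C^1$ in $t$ with values in $\mathsf S$.

Consequently $\rho=e^{-i\theta}(\partial_t-\mathcal B^\epsilon)\psi^\epsilon$ lies in $\mathsf S$ and solves $(P_k+u^\epsilon)\rho=-f^\epsilon m^\epsilon$. The Liouville property gives
$$\rho=H_k^\epsilon(f^\epsilon m^\epsilon)$$
for nonreal $k$. By continuity, this also holds for real $k$. Thus $\rho\to0$ in $\mathsf S$, uniformly on compact sets of nonexceptional $k$.

*Step 3: the data are locally constant.* For $g\in C_c^\infty$, Step 2 and skew-symmetry give $\frac d{dt}\|\Psi_+^\epsilon g\|_{L^2_x}^2\to0$, locally uniformly in $t$. Hence $A$ is constant.

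On a small circle around a pole, Step 2 gives $\psi_t=\mathcal B\psi$ in distributions. If both $\varphi(t)\ne0$ and $c(t)\varphi(t)$ solve this equation, then $c$ is constant, as one sees by pairing with a test function. Contour integration shows that $\psi_{-1}$ and $\kappa(t)\psi_{-1}$ are solutions, so $\kappa$ is constant. It then shows that $\psi_0$ is a solution, so $\gamma_\kappa$ is constant.

*Step 4: continuation.* Suppose the maximal interval around $0$ on which $u$ is generic has a finite endpoint $t_*$. The factors in (3.3) are determined by $A$: if $U_1^*U_1=U_2^*U_2$, then $U_1U_2^{-1}$ is both upper and lower, and likewise for $L$. So $\Sigma=UL^{-1}$ is constant on the interval, and by continuity has the same value at $t_*$.

By Lemma 3.2, $u(t_*)$ has no real exceptional point. Its nonreal poles have multiplicity one by the Gohberg–Sigal theorem, because the $\kappa_j$ are fixed and distinct. Thus $u(t_*)$ is generic, and openness contradicts maximality. ∎

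## 6. Multi-lumps

Let $\mathbf 1=(1,\dots,1)^{\mathsf T}$, $\phi^0=-\mathsf M^{-1}\mathbf 1$ and $Q_j=Q_{\kappa_j,\gamma_j}$.

**Lemma 6.1.** *The matrix $\mathsf M$ is invertible, and*
$$|(\mathsf M^{-1}g)_\kappa|\le C\langle\zeta_\kappa\rangle^{-1}|g|, \tag{6.1}$$
*with $C$ locally uniform in the $\kappa_j$. We have $R=-2i\partial_x\sum_\kappa\phi^0_\kappa$, and $\|R(t)-\sum_jQ_j(t)\|_E\to0$ as $|t|\to\infty$. Finally, $R(0)\in\mathcal O$, with scattering data $(\kappa_j,\gamma_j,0)$.*

*Proof.* In block form,
$$\mathsf M=\begin{pmatrix}\mathsf X&-i\mathsf C\\ i\bar{\mathsf C}&-\mathsf X^*\end{pmatrix},\qquad \mathsf C_{jn}=\int_0^\infty e^{i(\kappa_j-\bar\kappa_n)\lambda}\,d\lambda,$$
and $\mathsf C$ is positive definite. If $\mathsf M(z_1,z_2)=(g_1,g_2)$, then
$$\operatorname{Im}\big(\langle g_2,z_1\rangle-\langle g_1,z_2\rangle\big)=\langle\bar{\mathsf C}z_1,z_1\rangle+\langle\mathsf Cz_2,z_2\rangle .$$
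So $\mathsf M^{-1}$ is uniformly bounded. Row $\kappa$ of the system then gives (6.1).

The determinant is real, since $\overline{\mathsf M_{\kappa\kappa'}}=-\mathsf M_{\bar\kappa'\bar\kappa}$. The identity $[\operatorname{diag}(\kappa),\mathsf M]=\mathbf 1\mathbf 1^{\mathsf T}-1$ gives $\operatorname{tr}\mathsf M^{-1}=-\sum\phi^0_\kappa$. As $\partial_x\mathsf M=i$, the formula for $R$ follows. By (6.1),
$$\big|\nabla^n\log|\det\mathsf M|\big|\lesssim\sum_\kappa\langle\zeta_\kappa\rangle^{-n}\qquad(n\ge1). \tag{6.2}$$
This shows that $R(t)\in X$.

In the frame of $Q_j$, all $\zeta_\kappa$ with $\kappa\ne\kappa_j,\bar\kappa_j$ tend to infinity. So $\mathsf M^{-1}$ converges locally uniformly to the inverse of the remaining $2\times2$ block, extended by zero. Together with (6.2), this gives the convergence in $E$.

Set $m^0=1+\sum\phi^0_\kappa/(k-\kappa)$. The equation $\mathsf M\phi^0=-\mathbf 1$ says exactly that $e^{i\theta}m^0$ satisfies (3.1). The function $n=(P_k+R)m^0$ is rational in $k$, vanishes at infinity, and has at most simple poles. Moreover, $e^{i\theta}n$ satisfies (3.1). Its residue vector therefore lies in $\ker\mathsf M$, so $n=0$.

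By the Liouville property, $m^0$ is the function $m$ of the potential $R$. By (2.5), the poles of $H_k$ are simple and form the set $\mathcal K$.

Finally, $\|\phi^0(y)\|_{L^2_x}\to0$ as $|y|\to\infty$. So the solutions $\int e^{i\theta}m^0g\,dk$ of (2.1), for $g\in C_c^\infty$, have equal incoming and outgoing data. Thus $\Sigma=1$, and Lemma 3.2 applies. Since $m^0$ has no jump, $F=0$. ∎

## 7. Weak limits

Fix $u_0\in\mathcal O$. Let $R$ be the $N$-lump with the same $\kappa_j$ and $\gamma_j$.

For a Hilbert–Schmidt kernel $\Omega$, define the free wave
$$\Lambda[\Omega]=\frac1\pi\partial_x\iint\Omega(k,l)e^{i\theta(l)-i\theta(k)}\,dk\,dl .$$
Precisely, put $(\xi,\eta)=(l-k,k^2-l^2)$, so that $d\xi\,d\eta=2|l-k|\,dk\,dl$. At $t=0$, the Fourier transform of $\Lambda[\Omega]$ is $i\operatorname{sgn}(\xi)\Omega(k,l)$. In particular, $\||D|^{-1/2}\Lambda[\Omega]\|_{L^2}^2=2\|\Omega\|_2^2$.

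Put $F_l=F(\cdot,l)$ and
$$\mathbf f=\int e^{i\theta(l)}F_l\,dl .$$
This function of $(x,y,t)$ takes values in $L^2_k$, and $\|\mathbf f\|^2_{L^2_{x,k}}=2\pi\|F\|_2^2$.

**Lemma 7.1.** *We have*
$$u=R+\Lambda[F]+\partial_xq,\qquad q=\frac1\pi\langle e^{i\theta}\mu_-,\mathbf f\rangle_{L^2_k}-2i\sum_\kappa(\phi_\kappa-\phi^0_\kappa), \tag{7.1}$$
$$\sup_t\|q\|_{L^\infty L^1}\le C\|F\|_2,\qquad \lim_{|t|\to\infty}\|\phi-\phi^0\|_{L^\infty(L^1\cap L^2)}=0, \tag{7.2}$$
*with $C$ locally uniform in $u_0$. For any translations $z(t)\in\mathbb R^2$, we have $(u-R)(t,\cdot+z(t))\rightharpoonup0$ in $E$ as $|t|\to\infty$.*

*Proof.* By (3.2) and Proposition 5.1,
$$J(k)=\sqrt{2\pi}\,e^{-i\theta(k)}\Psi_-[F(k,\cdot)],$$
where $\|\Psi_-\|$ is independent of $(y,t)$. So $\|J\|_{L^2_{x,k}}\le C\|F\|_2$. Set
$$c_\kappa=\frac1{2\pi i}\int\frac{J(k)}{k-\kappa}\,dk .$$
Then $\|c\|_{L^\infty L^2}\le C\|F\|_2$.

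In fact $\|c\|_{L^\infty L^2}\to0$. To see this, keep $\Psi_-$ fixed and approximate $F$ by finite sums of products $g(k)\tilde g(l)$ of test functions. For each product, van der Corput's lemma and $\theta'''=24t$ give
$$\sup_{x,y}\Big|\int\frac{e^{-i\theta(k)}g(k)}{k-\kappa}\,dk\Big|\lesssim|t|^{-1/3}.$$

Conditions (3.1) and (3.5) read $\mathsf M\phi=-\mathbf 1-c$. By (6.1),
$$|\phi_\kappa-\phi^0_\kappa|\lesssim\langle\zeta_\kappa\rangle^{-1}|c|,\qquad \|\phi^0_\kappa\|_{L^2_x}^2\lesssim\langle\operatorname{Im}\zeta_\kappa\rangle^{-1}. \tag{7.3}$$
By (3.5), $\|\mu_-\|_{L^2_{x,k}}$ is then bounded uniformly in $(y,t)$. The Cauchy–Schwarz inequality gives (7.2).

Now let $k=ib$ with $b\to\infty$. By (3.5), $\mu(k)\to0$ in $L^\infty L^2$. So the equation $(P_k+u)m=0$ gives $u=-\lim 2ik\,\partial_x\mu(k)$ in distributions. Insert (3.5) and
$$e^{i\theta}J=\mathbf f+F(e^{i\theta}\mu_-).$$
Since $k/(k-l)\to1$ boundedly and $F$ is self-adjoint, the limit is (7.1).

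For the last claim, approximate $F$ as above. This writes $\mathbf f$ as a term that is small in $L^\infty_yL^2_{x,k}$ plus a term that is $O(|t|^{-1/3})$ in $L^\infty_{x,y}L^2_k$. Hence $q\to0$ in $L^1$ of unit discs, uniformly in their centres. The free wave $\Lambda[F]$ tends to zero against translates of any test function, by dispersion and density. Since $u-R$ is bounded in $E$, the claim follows. ∎

For an orthogonal projection $\Pi$ on $L^2_k$, let
$$A_\Pi^{-1}=\Pi(1+\Pi F\Pi)^{-1}\Pi .$$
Positivity of $A$ gives $\|A_\Pi^{-1}\|\le\|A^{-1}\|$, and this bound takes the place of a smallness assumption. When $\Pi=1_I$ we write $A_I^{-1}$.

Let $I_-(k,l)$ be the interval between $k$ and $l$, and let $I_+(k,l)$ be its complement. Define
$$\Gamma_\pm(k,l)=F(k,l)-\big\langle A^{-1}_{I_\pm(k,l)}F_l,F_k\big\rangle,\qquad u_\pm=\Lambda[\Gamma_\pm]\big|_{t=0}. \tag{7.4}$$
The correction term is at most $C\|F_k\|\|F_l\|$. Thus $\Gamma_\pm$ is a Hermitian Hilbert–Schmidt kernel. By the resolvent identity, it depends continuously on $F$.

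**Proposition 7.2.** *We have $u_\pm\in E$, and $W(-t)u(t)\rightharpoonup u_\pm$ in $E$ as $t\to\pm\infty$.*

*Proof.* Since $u(t)$ is bounded in $E$, it suffices to test against $w=\Lambda[\Omega]$ with $\Omega\in C_c^\infty(\{k\ne l\})$. We have $\langle R,w\rangle\to0$, because $R$ is bounded in $L^{3/2}$ and $w\to0$ in $L^3$. By (7.1), it remains to show that
$$-\langle q,w_x\rangle\to\iint2|l-k|\,(\Gamma_\pm-F)\,\overline\Omega\,dk\,dl. \tag{7.5}$$

*Step 1: solving the jump relation.* Let $\Pi_-$ be the orthogonal projection of $L^2_k$ onto the Hardy space of $\mathbb C_-$, and put $\Pi=e^{i\theta}\Pi_-e^{-i\theta}$. By (3.5), the function $n=e^{i\theta}(\mu_--p)$ satisfies
$$n=-\Pi\big(\mathbf f+Fn+F(e^{i\theta}p)\big).$$
Hence, for almost every $x$,
$$e^{i\theta}\mu_-=-A_\Pi^{-1}\mathbf f+O_{L^2_k}(|\phi|). \tag{7.6}$$
Fix the ratio $y/t$, different from all $12a_j$. By (7.2) and (7.3), $\|\phi\|_{L^2_x}\to0$.

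*Step 2: stationary phase for $\mathbf f$.* Where $\theta'$ has two real zeros $\alpha<\beta$, we have
$$x=12t\alpha\beta,\qquad y=6t(\alpha+\beta),\qquad \Delta:=|\theta''(\alpha)|=|\theta''(\beta)|=12|t|(\beta-\alpha).$$
Expressions involving $\alpha,\beta$ are taken to be zero elsewhere. With $y/t$ fixed,
$$\mathbf f=\sqrt{2\pi/\Delta}\,\Big(e^{i\theta(\alpha)\mp i\pi/4}F_\alpha+e^{i\theta(\beta)\pm i\pi/4}F_\beta\Big)+o_{L^2_{x,k}}(1). \tag{7.7}$$
If $F(k,l)=g(k)\tilde g(l)$ with $\tilde g\in C_c^\infty(\mathbb R\setminus\{y/12t\})$, this is ordinary stationary phase. At fixed $y$ we have $|dx|=\Delta|d\alpha|=\Delta|d\beta|$. So the main term has $L^2_{x,k}$ norm at most $C\|F\|_2$, and (7.7) extends to all $F$ by density.

*Step 3: the limit of $\Pi$.* Fix $x/t$ as well. If $g$ is a test function supported where $\theta'>0$, integration by parts gives
$$\int e^{-i\lambda k-i\theta(k)}g(k)\,dk=O\big((\lambda+|t|)^{-2}\big)\qquad(\lambda>0).$$
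Thus $\Pi g\to g$. In the same way, $\Pi g\to0$ if $\theta'<0$ on the support of $g$.

Since $\theta'=12t(k-\alpha)(k-\beta)$, the projection $\Pi$ converges strongly to $1_{I_\pm(\alpha,\beta)}$. The inverses are uniformly bounded, so $A_\Pi^{-1}\to A^{-1}_{I_\pm(\alpha,\beta)}$ strongly.

Insert (7.6) and (7.7) in (7.1), and use dominated convergence in $\alpha$ and $\beta$. We obtain
$$q=\frac2\Delta\Big[(\Gamma_\pm-F)(\alpha,\beta)e^{i\vartheta}+(\Gamma_\pm-F)(\beta,\alpha)e^{-i\vartheta}+\Gamma^0_\pm(\alpha,\beta)\Big]+\tilde q, \tag{7.8}$$
where $\vartheta=-2t(\beta-\alpha)^3\pm\pi/2$. The function $\Gamma^0_\pm$ is independent of $t$ and is $O(\|F_\alpha\|^2+\|F_\beta\|^2)$. The norm $\|\tilde q\|_{L^1_x}$ is uniformly bounded, and tends to zero for almost every fixed value of $y/t$.

*Step 4: pairing.* Two-dimensional stationary phase gives, uniformly in $(x,y)$,
$$-w_x=\frac{2(\beta-\alpha)^2}\Delta\Big[\Omega(\alpha,\beta)e^{i\vartheta}+\Omega(\beta,\alpha)e^{-i\vartheta}\Big]+O\big(t^{-2}\langle y/t\rangle^{-2}\big). \tag{7.9}$$
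The error contributes $O(|t|^{-1})$ to (7.5), by (7.2). The main term is $O(|t|^{-1}\langle y/t\rangle^{-2})$. So $\tilde q$ contributes $o(1)$, by dominated convergence in $y/t$.

Pair the main terms of (7.8) and (7.9), using $dx\,dy=72t^2(\beta-\alpha)\,d\alpha\,d\beta$. The resulting amplitudes are integrable and independent of $t$. The oscillating terms tend to zero by the Riemann–Lebesgue lemma. The two remaining terms give (7.5). ∎

## 8. No mass or energy is lost

For $f\in E$ and nonreal $k$, put
$$d_2(k;f)=-\int\frac{|\hat f|^2}{(2k+\eta/\xi)^2-\xi^2}\,d\xi\,d\eta .$$

**Proposition 8.1.** *For $u_0\in\mathcal O$ and $k\in\mathbb C_+$,*
$$d(k)=-\sum_j\frac{4\pi b_j}{(k-\kappa_j)(k-\bar\kappa_j)}+d_2(k;u_\pm). \tag{8.1}$$

*Proof.* Define
$$h(s)=\iint_{\alpha<s<\beta}|\Gamma_\pm(\alpha,\beta)|^2\,d\alpha\,d\beta,\qquad \ell(I)=\log{\det}_2(1+1_IF1_I).$$
We first show that, for either sign,
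$$h(s)=\ell((-\infty,s))+\ell((s,\infty))-\ell(\mathbb R). \tag{8.2}$$
Both sides are continuous in $F$. So we may assume that $F$ is Hermitian, smooth, compactly supported and of finite rank, with $1+F>0$.

Let $\Gamma_I=F-FA_I^{-1}F=F(1+1_IF)^{-1}$. When $I$ is enlarged at an endpoint $\beta$, the function $\ell(I)$ has derivative $\Gamma_I(\beta,\beta)-F(\beta,\beta)$. Under the same variation, $\Gamma_I(k,l)$ has derivative $-\Gamma_I(k,\beta)\Gamma_I(\beta,l)$. The two endpoints enlarge $I_\pm(\alpha,\beta)$ by moving in opposite directions, so
$$\partial_\alpha\partial_\beta\,\ell(I_\pm(\alpha,\beta))=|\Gamma_\pm(\alpha,\beta)|^2 .$$
Integrating over $\alpha<s<\beta$ gives (8.2).

A triangular Hilbert–Schmidt operator $K$ is quasinilpotent, so $\det_2(1+K)=1$. The product formula for $\det_2$ then gives
$${\det}_2\big((1+K)^*(1+K)\big)=e^{-\|K\|_2^2}.$$
Apply this to $U$ on $L^2(-\infty,s)$ and to $L$ on $L^2(s,\infty)$. By (3.3),
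$$\ell((-\infty,s))=-\|(U-1)1_{(-\infty,s)}\|_2^2,\qquad \ell((s,\infty))=-\|(L-1)1_{(s,\infty)}\|_2^2 .$$
Therefore $h'\in L^1$, and (3.4) gives $h'(s)=-\frac1\pi\operatorname{Im}d(s+i0)$.

By (7.4) and a change of variables,
$$d_2(k;u_\pm)=-\iint_{\alpha<\beta}\frac{(\beta-\alpha)|\Gamma_\pm|^2}{(\alpha-k)(\beta-k)}\,d\alpha\,d\beta=-\int\frac{h(s)\,ds}{(s-k)^2}=\frac1\pi\int\frac{\operatorname{Im}d(s+i0)}{s-k}\,ds .$$

On the other hand, Lemmas 2.1 and 3.1 show that
$$d(k)+\sum_j\frac{4\pi b_j}{(k-\kappa_j)(k-\bar\kappa_j)}$$
is bounded and holomorphic in $\mathbb C_+$. Its imaginary part is the Poisson integral of $\operatorname{Im}d(s+i0)$. So it differs from $d_2(k;u_\pm)$ by a constant. Both functions tend to zero as $k\to i\infty$, so the constant is zero. ∎

**Proposition 8.2.** *For $u\in X$ and $k=ib$ with $b\to\infty$,*
$$d(k)=d_2(k;u)+\frac1{8k^4}\int u^3+o(b^{-4}). \tag{8.3}$$

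*Proof.* The Cauchy–Schwarz inequality in (2.2) gives
$$\|G_kf\|_{L^\infty L^2}\lesssim b^{-1/2}\||D|^{-1/2}f\|_{L^2}. \tag{8.4}$$
Use this for $|\xi|>b^{-1/2}$. For $|\xi|\le b^{-1/2}$, use the $L^1L^2\to L^\infty L^2$ bound and Bernstein's inequality. The result is
$$\|G_k(ug)\|_{L^\infty H^1}\lesssim b^{-1/4}\|u\|_X\|g\|_{L^\infty H^1}.$$
A Neumann series now gives $\|\mu\|_{L^\infty H^1}\lesssim b^{-1/2}$. In particular, $|\mu|\le1/2$ for large $b$.

The operator $T=\partial_xG_k$ has symbol $i/(2k+\xi+\eta/\xi)$, of modulus at most $1/(2b)$. Interpolating with (8.4) gives
$$\|Tf\|_{L^4H^{r-1/4}}\lesssim b^{-3/4}\|f\|_{L^2H^r}. \tag{8.5}$$
We have $\mu_x=T(um)$, with $um$ bounded in $L^2H^1$. Thus $\mu_x,\mu_{xx},\mu_y\in L^2$.

Set $\sigma=\mu_x/m$. By (8.5), $\|\sigma\|_{L^4H^{3/4}}\lesssim b^{-3/4}$. Since $H^{3/4}$ is an algebra, (8.5) also gives $\|T\sigma^2\|_{L^4}\lesssim b^{-9/4}$. By the chain rule,
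$$P_k\log m=-u-\sigma^2,\qquad P_k(\mu-\log m)=\sigma^2-u\mu .$$
Differentiating the first identity in $x$ gives $\sigma=T(u+\sigma^2)$.

We integrate the second identity over the plane. The boundary terms vanish, because $|\mu-\log m|\lesssim|\mu|^2$ and, by (2.2), $\|\mu(y)\|_{L^2_x}\to0$ as $|y|\to\infty$. Hence
$$d(k)=\int\sigma^2=\int(Tu)^2+2\int Tu\;T\sigma^2+\int(T\sigma^2)^2 .$$
The first term is $d_2(k;u)$.

The multipliers $-2ikT$ converge strongly to the identity on $L^2$ and on the complexification of $E$. It follows that $-2ik\sigma\to u$ in $L^4$, and then that $(-2ik)^3T\sigma^2\to u^2$ in $L^2$. So the second term is $\frac1{8k^4}\int u^3+o(b^{-4})$, and the third is $O(b^{-6})$. ∎

For $f\in E$ and $k=ib\to i\infty$, dominated convergence gives
$$d_2(k;f)=-\frac{\|f\|_{L^2}^2}{4k^2}+\frac{\int f\,\partial_x^{-1}f_y}{4k^3}-\frac{\|f\|_{\dot E}^2}{16k^4}+o(b^{-4}).$$
Insert this and (8.3) in (8.1). **The coefficients of $k^{-2}$ and $k^{-4}$ give the two identities (1.2).**

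A single lump has $F=0$ by Lemma 6.1. Applying (1.2) to it gives
$$\mathcal M(Q_j)=16\pi b_j,\qquad \mathcal E(Q_j)=64\pi b_j(3a_j^2-b_j^2). \tag{8.6}$$

## 9. Proofs of the theorems

**Proof of Theorem 1.** The set $\mathcal O$ is open by Section 3 and dense by Proposition 4.1. It contains $0$, and it contains the $N$-lumps by Lemma 6.1. The identities (1.2) were proved in Section 8.

Let $Z(t)=\sum_jQ_j(t)+W(t)u_\pm$. The lumps have distinct velocities, and free waves tend weakly to zero in every frame. So the summands are asymptotically orthogonal in $L^2$ and in $E$. In either space, Lemmas 6.1 and 7.1 and Proposition 7.2 give
$$\langle u(t),Q_j(t)\rangle\to\|Q_j\|^2,\qquad \langle u(t),W(t)u_\pm\rangle\to\|u_\pm\|^2 .$$
Consequently, in either norm,
$$\|u(t)-Z(t)\|^2=\|u(t)\|^2-\sum_j\|Q_j\|^2-\|u_\pm\|^2+o(1). \tag{9.1}$$

In $L^2$, the right side tends to zero by (1.2) and (8.6). Interpolating with the $L^6$ bound gives $u-Z\to0$ in $L^3$. Also $W(t)u_\pm\to0$ in $L^3$, by dispersion and density in $E$. Hence $\int u(t)^3\to\sum_j\int Q_j^3$.

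Conservation of energy, (1.2) and (8.6) now give
$$\|u(t)\|_{\dot E}^2\to\sum_j\|Q_j\|_{\dot E}^2+\|u_\pm\|^2_{\dot E}.$$
So (9.1) tends to zero in $E$ as well. ∎

**Proof of Theorem 2.** Let $u_0\to R_0(0)$ in $X$. By Lemma 6.1 and Section 3, $u_0$ eventually lies in $\mathcal O$ and has $N$ poles in $\mathbb C_+$. Its parameters $\kappa_j,\gamma_j$ converge to those of $R_0$, and $\|F\|_2\to0$. Let $R$ be the $N$-lump with the parameters of $u_0$. The limit as $t\to\pm\infty$ follows from Theorem 1 and Lemma 6.1.

It remains to prove the uniform bound. All the estimates below are uniform in $t$. By (7.1), (7.2) and (6.2),
$$|\langle u-R,R\rangle_{L^2}|\lesssim\|F\|_2\big(\||D|^{1/2}R\|_{L^2}+\|R_x\|_{L^1L^\infty}\big)\lesssim\|F\|_2 .$$
Therefore
$$\|u-R\|_{L^2}^2=\mathcal M(u_0)-\mathcal M(R)-2\langle u-R,R\rangle_{L^2}\to0,$$
and $u-R\to0$ in $L^3$ by interpolation. Finally,
$$\|u-R\|_{\dot E}^2=\mathcal E(u_0)-\mathcal E(R)+2\int(u^3-R^3)-2\big\langle u-R,\,-R_{xx}+6\partial_y^2\log|\det\mathsf M|\big\rangle_{L^2}.$$
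The second entry of the inner product is bounded in $L^2$ by (6.2). So the right side tends to zero, uniformly in $t$. ∎
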